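\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\bfC}{{\mathbf C}}
\newcommand{\bfR}{{\mathbf R}}
\newcommand{\bfQ}{{\mathbf Q}}
\newcommand{\bfZ}{{\mathbf Z}}
\newcommand{\bfP}{{\mathbf P}}
\newcommand{\Gm}{{\mathbf G}_m}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fo}{\mathfrak o}
\newcommand{\TT}{\widetilde T}
\newcommand{\git}{/\!\!/}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Fut}{\operatorname{Fut}}
\newcommand{\lct}{\operatorname{lct}}
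\newcommand{\dv}{\operatorname{div}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}

\title{Deformations and moduli of Fano varieties with weighted solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study weighted solitons on Fano varieties with klt singularities, for an arbitrary positive weight. Given a variety with a soliton, we determine which members of its equivariant Kuranishi family carry a soliton, for the given weight and for all nearby weights. They correspond to the points which are polystable with respect to the weighted Futaki character. This refines a theorem of Futaki for Fano manifolds and extends it to singular varieties. We also show that, for every weight, the Fano varieties with solitons and with a fixed equivariant Hilbert function are the points of a projective good moduli space.
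\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a Fano variety of dimension $n$, that is, a normal complex projective variety with klt singularities and ample $-K_X$. Let $T$ be an algebraic torus acting effectively on $X$. The action gives weight decompositions
$$R_m:=H^0(X,-mK_X)=\bigoplus_\alpha R_{m,\alpha}.$$
We call $h(m,\alpha)=\dim R_{m,\alpha}$ the \emph{Hilbert function} of the $T$-variety $X$. It is locally constant in families. The closure $P$ of the set of all $\alpha/m$ with $h(m,\alpha)\neq0$ is the canonically normalized moment polytope. A \emph{weight} is a positive smooth function $v$ on $P$.

When $X$ is smooth, a \emph{$v$-soliton} is a K\"ahler form $\omega\in 2\pi c_1(X)$, invariant under the maximal compact subgroup of $T$, whose moment map $\mu_\omega$ satisfies
$$\Ric(\omega)-\omega=\sqrt{-1}\,\partial\overline\partial\log v(\mu_\omega).$$
When $X$ is singular, it is a finite energy solution of the corresponding Monge-Amp\`ere equation, see \cite{BW}, \cite{HL}. Constant, exponential and affine weights give K\"ahler-Einstein metrics, K\"ahler-Ricci solitons and Mabuchi solitons respectively.

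We consider $\bfQ$-Gorenstein deformations together with the $T$-action. Suppose that $X_0$ has a $v$-soliton, and let $G=\Aut^T(X_0)$ be the centralizer of $T$ in $\Aut(X_0)$, which is reductive. Each weight $u$ defines a real character $\chi_u\in\operatorname{Hom}(G,\Gm)\otimes\bfR$. Its value on a one parameter subgroup $\lambda$ is the $u$-weighted Futaki invariant of the product test configuration given by $\lambda$. For an affine $G$-scheme $B$ and a real character $\chi$ we put
$$B^{ss}(\chi)=\{t\in B \mid \langle\chi,\lambda\rangle\ge0\text{ whenever }\lim_{z\to0}\lambda(z)t\text{ exists}\}.$$
A point of $B^{ss}(\chi)$ is \emph{$\chi$-polystable} if its orbit is closed in $B^{ss}(\chi)$. Our first result is the following.

\begin{theorem}\label{local}
Suppose that the Fano variety $X_0$ has a $v$-soliton. There are an affine $G$-scheme $B$ of finite type with a fixed point $0$, a $G$-equivariant family $\{X_t\}_{t\in B}$ which is a miniversal deformation of the $T$-variety $X_0$, and $\epsilon>0$ with the following property. For every $t\in B$ and every weight $u$ with $\sup_P|u-v|<\epsilon$, these two conditions are equivalent.
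\begin{enumerate}
\item[(1)] $X_t$ has a $u$-soliton.
\item[(2)] $t$ is $\chi_u$-polystable.
\end{enumerate}
In particular, $X_t$ has a $v$-soliton if and only if the orbit $G\cdot t$ is closed. Moreover $\Aut^T(X_t)$ is the stabilizer $G_t$ for all $t\in B$.
\end{theorem}

\begin{corollary}\label{all}
The following conditions, each required for all $t$ near $0$, are equivalent.
\begin{enumerate}
\item[(1)] $X_t$ has a $v$-soliton.
\item[(2)] $\dim\Aut^T(X_t)=\dim\Aut^T(X_0)$.
\item[(3)] The identity components of $\Aut^T(X_t)$ and $\Aut^T(X_0)$ are isomorphic.
\end{enumerate}
\end{corollary}

The quotients $B\git G$ are \'etale charts of a global moduli space. The notion of $v$-semistability in the next statement is recalled in Section 2.

\begin{theorem}\label{global}
Fix $T$, a Hilbert function $h$ and a weight $v$. Then $v$-semistability is a Zariski open condition, and the $v$-semistable Fano $T$-varieties with Hilbert function $h$ form an algebraic stack $\cM_v$ of finite type. This stack has a good moduli space $M_v$, which is a projective scheme. The closed points of $M_v$ correspond bijectively to the isomorphism classes of Fano $T$-varieties with Hilbert function $h$ which have $v$-solitons.
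\end{theorem}

If $X_0$ is smooth, the germ $(B,0)$ is the $T$-fixed part of the Kuranishi space. It is the whole Kuranishi space when the $T$-action extends to all fibers. In that case Corollary \ref{all} is the theorem of Futaki \cite[Theorem 1.1]{Fut}, which generalized the K\"ahler-Einstein case due to Cao-Sun-Yau-Zhang \cite{CSYZ}. Theorem \ref{local} decides existence on each single fiber. It also allows singularities, and hence obstructed deformations, and it allows the weight to move.

For manifolds, criteria on single fibers go back to Br\"onnle \cite{Bro} and Sz\'ekelyhidi \cite{Sze} for cscK metrics. Hallam \cite{Hal} treated weighted cscK metrics with a fixed weight, and Sektnan-Tipler \cite{ST} treated cscK metrics with a moving polarization. Delcroix \cite{Del} showed that the existence of solitons is sensitive to the weight. Inoue \cite{Ino} constructed an analytic moduli space of smooth Fano manifolds with K\"ahler-Ricci solitons.

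For trivial $T$, Theorem \ref{global} is the K-moduli theorem, proved in \cite{Jia}, \cite{BLX}, \cite{BX}, \cite{ABHX}, \cite{BHLX}, \cite{LXZ}, \cite{CP}, \cite{XZ} and related works; see \cite{Xu}. For K\"ahler-Ricci solitons, a proper good moduli space was announced as a goal in the introduction of \cite{BLXZ}, and examples were described by Miao-Wang \cite{MW}. Odaka \cite{Oda} constructed proper moduli spaces for the related class of Calabi-Yau cones. To our knowledge Theorem \ref{global} is new already for exponential weights. We make no convexity assumption on $v$. We do not treat pairs with a boundary divisor.

The paper is organized as follows. Throughout we carry an auxiliary divisor with a real coefficient $c$. In Sections 2 and 3 we adapt the arguments of \cite{BJ}, \cite{BLX}, \cite{LXZ}, \cite{BLXZ} and \cite{BLZ} to this setting, and obtain openness and optimal degenerations. In Section 4 we construct the moduli spaces, following the strategy of \cite{BX} and \cite{ABHX}. In Section 5 we show that a small change of $(v,c)$ is a variation of GIT, and in Section 6 we prove Theorem \ref{local}. In Section 7 we prove properness by a continuity method in $c$. This is an algebraic analogue of varying the cone angle, c.f. \cite{LWX1}, \cite{ADL}; two other proofs in the unweighted case are given in \cite{BHLX}, \cite{LXZ} and in \cite{BLXZ2}. In Section 8 we prove projectivity, using Harder-Narasimhan filtrations as in \cite{CP} and twisted families as in \cite{XZ}.

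\section{Weighted stability thresholds}

In this section and the next, the ground field is any algebraically closed extension of $\bfC$, and $T$ need not act effectively. Fix a real number $c\in[0,1)$ and a $T$-eigenvector $0\ne s\in R_r$, and put $H=\frac1r\dv(s)$. When $c=0$ the divisor $H$ plays no role. The letter $m$ runs over the multiples of a sufficiently divisible integer $r_0$. Put
$$a_{m,\alpha}=\frac{v(\alpha/m)}{m\sum_\beta v(\beta/m)h(m,\beta)},\qquad C_v=\frac{\max v}{\min v}.$$
An \emph{$m$-basis divisor} is a divisor
\begin{equation}\label{basis}
D=cH+(1-c)\sum_{\alpha,j}a_{m,\alpha}\dv(\sigma_{\alpha,j})\ \sim_{\bfR}\ -K_X,
\end{equation}
where $\{\sigma_{\alpha,j}\}_j$ is a basis of $R_{m,\alpha}$ for each $\alpha$.

Let $\nu$ be a $T$-invariant quasi-monomial valuation with log discrepancy $A(\nu)$. For a subspace $V\subset R_m$ we write $\nu(V)$ for the minimum of $\nu$ on $V$, and $\fb(V)$ for the base ideal. We put $\tau(\nu)=\sup\{\nu(\sigma)/m\mid m>0,\ 0\neq\sigma\in R_m\}$. Let $S_m(\nu)$ be the maximum of $\nu(D)$ over the $m$-basis divisors. It is attained by the bases compatible with the filtration defined by $\nu$.

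\begin{lemma}\label{okounkov}
For a linearly bounded multiplicative $T$-invariant filtration of $\bigoplus R_m$, with jumping numbers $p_{\alpha,j}$ on $R_{m,\alpha}$, the sums $\sum a_{m,\alpha}p_{\alpha,j}$ converge as $m\to\infty$. In particular $S(\nu)=\lim S_m(\nu)$ exists. For each $\epsilon>0$ we have $S_m\le(1+\epsilon)S$ for all large $m$, uniformly in $\nu$.
\end{lemma}

\begin{proof}
This is the argument of \cite[\S2]{BJ}, c.f. \cite[\S4]{BLXZ}, \cite{MW}. Assign to $0\neq\sigma\in R_{m,\alpha}$ the vector $(m,\alpha,\mathfrak v(\sigma))$, where $\mathfrak v$ is a flag valuation. These vectors form a semigroup with $\dim R_m$ elements in degree $m$. The rescaled counting measures converge to the normalized Lebesgue measure $\rho$ on its Okounkov body, which projects onto $P$. The filtration has a concave transform $g$. At interior points $g$ bounds the rescaled jumping numbers from above, and their mean converges to $\int g\,d\rho$, see \cite{BC}, \cite{Bou}. Hence the weighted means converge to $\int vg\,d\rho/\int v\,d\rho$.

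Concave functions with values in $[0,1]$ are equicontinuous on compact subsets of the relative interior. So their Riemann sums converge uniformly, and $S_m\le S+o(1)\tau$ uniformly in $\nu$. Concavity also gives $\tau(\nu)\le(n+1)\int g\,d\rho$, which proves the last assertion.
\end{proof}

We write $S=S_{v,c}$ when necessary, and $S_v=S_{v,0}$. Thus $S_{v,c}(\nu)=c\,\nu(H)+(1-c)S_v(\nu)$, and $S_1$ is the usual expected vanishing order. We have
\begin{equation}\label{compare}
S_v\le\tau\le(n+1)S_1\le(n+1)C_vS_v .
\end{equation}
Define $\delta=\delta_{v,c}(X,H)=\inf A/S$ and $\delta_m=\inf A/S_m$, the infima being taken over the nontrivial invariant quasi-monomial valuations. By Lemma \ref{okounkov}, $\delta_m\to\delta$. The log canonical threshold of an invariant divisor is computed on an equivariant resolution, so $\delta_m$ is the infimum of $\lct(X;D)$ over the $m$-basis divisors. We say that $(X,H)$ is \emph{$(v,c)$-semistable} if $\delta\ge1$. For $c=0$ we say that $X$ is \emph{$v$-semistable}.

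\begin{lemma}\label{flags}
\begin{enumerate}
\item[(a)] $\delta_m$ is attained by an invariant divisorial valuation.
\item[(b)] Let $T'\supset T$ be a torus acting on $(X,H)$. Then $\delta$ is unchanged if $T$ is replaced by $T'$ and $v$ by its pull-back.
\item[(c)] In a family, $\delta$ does not increase under specialization.
\end{enumerate}
\end{lemma}

\begin{proof}
To complete flags $\{V_{\alpha,j}\}_j$ in the spaces $R_{m,\alpha}$ attach the formal product
$$\mathfrak a=\cO(-H)^c\prod_{\alpha,j}\fb(V_{\alpha,j})^{(1-c)a_{m,\alpha}}.$$
We have $\nu(\mathfrak a)\le S_m(\nu)$, with equality if the flags refine the filtration of $\nu$. So $\delta_m$ is the minimum of $\lct(\mathfrak a)$, which is a constructible lower semicontinuous function on a product of flag varieties. This gives (a). It gives (c) because flag varieties are proper. The locus where the minimum is attained is closed and $T'$-stable, so it contains a $T'$-fixed point. Thus $\delta_m$ is attained by a $T'$-invariant valuation. On such valuations the two definitions of $S_m$ agree, and (b) follows.
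\end{proof}

A \emph{$\bfQ$-complement} of $X$ is an effective $\Gamma\sim_\bfQ-K_X$ such that $(X,\Gamma)$ is lc. It is an \emph{$N$-complement} if $N\Gamma\in|-NK_X|$. We use three results of Blum-Liu-Xu \cite[Theorem 3.5, Propositions 2.4 and 4.1]{BLX}.
\begin{itemize}
\item There is $N=N(n)$ such that every divisorial lc place of a $\bfQ$-complement is an lc place of an $N$-complement.
\item $S_1$ is continuous on the cone complex of a log resolution.
\item If a family of Fano varieties with $\bfQ$-complements over a smooth variety has a fiberwise log resolution, then $S_1$ of each toroidal lc place is independent of the fiber.
\end{itemize}

\begin{proposition}\label{constructible}
In a family of pairs $(X,H)$ over a base of finite type, the function $\min\{\delta,1\}$ of the geometric fibers is constructible and lower semicontinuous. If $\delta<1$, then $\delta$ is attained by an invariant quasi-monomial valuation.
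\end{proposition}

\begin{proof}
Suppose $\delta<1$, and let $\nu_m$ be a divisorial valuation attaining $\delta_m<1$. Then $\nu_m$ is an lc place of the lc pair $(X,\delta_mD)$ for an $m$-basis divisor $D$. Adding a general divisor, we obtain an lc pair whose boundary is $\bfR$-linearly equivalent to $-K_X$. These conditions on the coefficients define a rational polytope, so $\nu_m$ is an lc place of a $\bfQ$-complement, hence of an $N$-complement. We may assume that $N\ge2$ and $r_0\mid N$. The subspace $V=\{\sigma\in R_N\mid\nu_m(\sigma)\ge NA(\nu_m)\}$ is invariant, $(X,\fb(V)^{1/N})$ is lc, and $\nu_m$ is an lc place of it. By Lemma \ref{okounkov}, $A(\nu_m)/S(\nu_m)\to\delta$.

Consider all pairs consisting of a fiber and an invariant $V\subset R_N$ with $(X,\fb(V)^{1/N})$ lc. They form a constructible subset of a union of Grassmann bundles. By noetherian induction it is covered by the images of finitely many smooth varieties $I_j$ with the following property. Over $I_j$ there is an equivariant fiberwise log resolution of $\fb(V)$ and $H$, which also resolves a general member $N\Gamma$ of $V$. The lc places of $(X,\Gamma)$ are those of $(X,\fb(V)^{1/N})$. They are invariant, and they form a finite cone complex $\Sigma_j$ independent of the point of $I_j$. The functions $A$, $\nu\mapsto\nu(H)$ and $S_1$ on $\Sigma_j$ are also independent of that point.

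We claim that the same holds for $S_v$. Fix a rational point $\nu\in\Sigma_j$, and put $\widehat S_v=S_v(\nu)\int v\,d\rho$. This is additive in $v$, and $\int v\,d\rho$ depends only on $h$. By semicontinuity of the dimensions of the filtered pieces of $R_{m,\alpha}$, the value of $\widehat S_v$ at any point of $I_j$ is at least its generic value. The same is true for the weight $b-v$, where $b>\max v$ is a constant. Since $\widehat S_v+\widehat S_{b-v}=b\widehat S_1$ is constant, so is $\widehat S_v$.

If $\nu\le\nu'$ coordinatewise in a cone, then $0\le S_v(\nu')-S_v(\nu)\le C_v(S_1(\nu')-S_1(\nu))$. Comparing two points with their coordinatewise minimum, we see that $S_v$ is continuous on $\Sigma_j$. The claim follows.

Thus $A/S$ attains a minimum $\theta_j$ on $\Sigma_j\setminus\{0\}$, when this set is nonempty, and $\theta_j$ is independent of the point of $I_j$. For each geometric fiber, $\min\{\delta,1\}$ is the minimum of $1$ and of those $\theta_j$ for which $I_j$ has a point over it. This proves constructibility and attainment. Lower semicontinuity follows from Lemma \ref{flags}(c).
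\end{proof}

Let $\cF$ be the stack of families of Fano $T$-varieties with Hilbert function $h$. As usual, the reflexive powers of the relative canonical sheaf are required to be flat and to commute with base change. The standard construction (see \cite{Xu}), applied to the $T$-fixed loci of Hilbert schemes, shows that $\cF$ is algebraic and locally of finite type, with affine diagonal. The spaces $R_{m,\alpha}$ form vector bundles $\cR_{m,\alpha}$ on $\cF$. For a fixed $r$, let $\cP\to\cF$ be the bundle of lines in $\cR_{r,0}$. It parametrizes the pairs $(X,H)$ with $T$-invariant $s$.

\begin{corollary}\label{gap}
The semistable loci $\cM_v=\cM_{v,0}\subset\cF$ and $\cM_{v,c}\subset\cP$, $0<c<1$, are open substacks of finite type. For each $(v,c)$ there is $\eta>0$ such that every object with $\delta_{v,c}>1-\eta$ is $(v,c)$-semistable.
\end{corollary}

\begin{proof}
If $\delta_{v,c}\ge1/2$, then the usual $\delta$-invariant of $X$ is at least $(1-c)/2C_v$, by \eqref{compare} and Lemma \ref{flags}(b) for the trivial torus. Fano varieties of fixed dimension and volume with $\delta$-invariant bounded below are bounded \cite{Jia}. Now apply Proposition \ref{constructible}.
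\end{proof}

\section{Optimal degenerations}

In this section we show that an unstable pair has a destabilizing degeneration which does not lower $\delta$.

Let $\xi$ be a $\Gm$-action on $(X,H)$ commuting with $T$. Let $p_{\alpha,j}$ be its weights on $R_{m,\alpha}$ and $p_s$ its weight on $s$. Put
\begin{equation}\label{em}
e_m=\frac{c\,p_s}{r}+(1-c)\sum_{\alpha,j}a_{m,\alpha}p_{\alpha,j},\qquad \Fut(\xi)=-\lim_{m\to\infty} e_m ,
\end{equation}
and let $\ell(\xi)=-\lim_m\min_{\alpha,j}p_{\alpha,j}/m$. On the cocharacters of a torus, $\Fut=\Fut_{v,c}$ is linear, and $\ell$ is convex and positively homogeneous.

A \emph{special test configuration} of $X$ is a $T$-equivariant test configuration over $\mathbf A^1$ which is a $\bfQ$-Gorenstein family of Fano varieties. Its central fiber $Z$ carries the limit $H_Z$ of $H$ and a $\Gm$-action $\xi$. The order of vanishing along $Z$ restricts to an invariant valuation $\nu$ of $X$, which is divisorial or trivial. If $x$ is the coordinate of $\mathbf A^1$, the relative anticanonical sections of degree $m$ are
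\begin{equation}\label{rees}
\bigoplus_{p\in\bfZ}\{\sigma\in R_m\mid\nu(\sigma)-mA(\nu)\ge p\}\,x^{-p},
\end{equation}
see \cite{BHJ}, \cite{Fuj}. Our sign convention is that the $p$-th summand has weight $p$. It follows that
\begin{equation}\label{fut}
A(\nu)-S(\nu)=\Fut(\xi),\qquad A(\nu)=\ell(\xi).
\end{equation}
Applying this to product configurations, we see that $\Fut$ vanishes identically on a semistable pair.

The next lemma is extracted from the proof of \cite[Lemma 3.1]{LXZ}. All divisors on $X$ in it are effective $\bfQ$-Cartier $\bfQ$-divisors.

\begin{lemma}\label{complement}
Let $\nu$ be quasi-monomial. Suppose that $(X,\Delta+\Gamma_j)$ are klt log Fano pairs with $A(\nu)-\nu(\Delta+\Gamma_j)\to0$. Then $\nu$ is an lc place of a $\bfQ$-complement $\Gamma\ge\Delta$.
\end{lemma}

\begin{proof}
Write $\nu$ as a point with $\bfQ$-linearly independent coordinates in a cone $\bfR^q_{>0}$ of monomial valuations. The functions $\phi_j(w)=A(w)-w(\Delta+\Gamma_j)$ are convex and homogeneous, and $0\le\phi_j\le A$. So they are uniformly Lipschitz near $\nu$. By Diophantine approximation \cite[Lemma 2.7]{LX2}, $\nu$ lies in the cone spanned by integral vectors $w_1,\dots,w_q$ at arbitrarily small distance from the ray $\bfR_{\geq1}\nu$. Hence, given $\epsilon_0\in(0,1)$, we can choose the $w_i$ and then $j$ so that the corresponding prime divisors $E_i$ have log discrepancy less than $\epsilon_0$ for $(X,\Delta+\Gamma_j)$.

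By \cite[Corollary 1.4.3]{BCHM} there is a $\bfQ$-factorial $Y\to X$ extracting exactly the exceptional ones among the $E_i$, and $Y$ is of Fano type. Let $\Delta'$ be the strict transform of $\Delta$ with the $E_i$ removed. Then $Y$ has a $\bfQ$-complement containing $\Delta'+(1-\epsilon_0)\sum E_i$. If $\epsilon_0$ is small in terms of $n$ and the coefficients of $\Delta$, then \cite[Lemma 3.2]{LXZ} says that $Y$ has one containing $\Delta'+\sum E_i$. Let $\Gamma$ be its image on $X$. The nonnegative convex function $A(w)-w(\Gamma)$ vanishes at each $w_i$, hence at $\nu$.
\end{proof}

We also need the finite generation theorem of Liu-Xu-Zhuang \cite[Theorem 4.2]{LXZ}. Let $\nu$ be monomial on a log smooth model $(Y,E)$ of $X$. Assume that $\nu$ is an lc place of a $\bfQ$-complement whose strict transform contains an effective ample $\bfQ$-divisor not containing any stratum of $E$. Then the associated graded ring $\gr_\nu R$ of $R=\bigoplus R_m$ is finitely generated, and $\Proj\gr_\nu R$ is klt.

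\begin{proposition}\label{optimal}
If $\delta<1$, then $\delta$ is attained by the valuation of a special test configuration.
\end{proposition}

\begin{proof}
Let $\nu$ be the minimizer found in Proposition \ref{constructible}. After blowing up strata, we may assume that $\nu$ is monomial, with $\bfQ$-linearly independent coordinates, at the generic point $\zeta$ of a stratum of an equivariant log smooth model $(Y,E)$. Let $L$ be a very ample $T$-linearized line bundle on $Y$. For large $l$, multiplication by an eigensection of $-lK_X|_Y-L$ identifies $H^0(Y,L)$ with an invariant subspace $V\subset R_l$. Choose an eigenvector $\sigma\in V$ with $\nu(\sigma)=\nu(V)$.

Put $j=\lfloor m/2l\rfloor$. The dimension of $\sigma^jR_{m-jl}$ is at least a fixed positive fraction of $\dim R_m$. Any two filtrations of a vector space have a common compatible basis, a device taken from \cite{AZ}. So for large $m$ there are $m$-basis divisors $D_m$ with $\nu(D_m)=S_m(\nu)$ and $\delta_mD_m\ge2\epsilon\dv(\sigma)$, where $\epsilon\in\bfQ_{>0}$ is independent of $m$. The pairs $(X,\delta_mD_m)$ are lc, and the log discrepancy of $\nu$ tends to $0$. After lowering the coefficients slightly, we can apply Lemma \ref{complement} with $\Delta=\epsilon\dv(\sigma)$. We obtain a $\bfQ$-complement $\epsilon\dv(\sigma)+\Gamma'$ with $\nu$ as an lc place. This remains true when $\sigma$ is replaced by a general element of $V$, since being lc is an open condition. Therefore $\gr_\nu R$ is finitely generated and $\Proj\gr_\nu R$ is klt.

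Choose finitely many eigensections $f_i$, including a power of $s$, whose initial forms generate $\gr_\nu R$. In local coordinates $y$ at $\zeta$, each initial form is a single monomial $b_iy^{\beta_i}$, with $b_i$ in the residue field. It is also the initial form of $f_i$ for every monomial valuation $w$ in a neighborhood $U$ of $\nu$. Hence products of the $f_i$ which form a $\nu$-compatible basis of $R_{m,\alpha}$ form a $w$-compatible basis for all $w\in U$. It follows that $\gr_wR\cong\gr_\nu R$, and that $S$ is linear on $U$. The linear function $A-\delta S$ is nonnegative on $U$ and vanishes at $\nu$, so it vanishes on $U$. An integral multiple of a rational point of $U$ gives the required test configuration.
\end{proof}

\begin{lemma}[c.f. \cite{LWX2}, \cite{BLZ}]\label{preserve}
Let $0<\theta\le\min\{\delta(X,H),1\}$. If the valuation of a special test configuration satisfies $A(\nu)=\theta S(\nu)$, then its central fiber satisfies $\delta(Z,H_Z)\ge\theta$.
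\end{lemma}

\begin{proof}
By \eqref{fut}, $A(\nu)-\theta S(\nu)=\Phi(\xi)$, where $\Phi=\theta\Fut+(1-\theta)\ell$ is convex and positively homogeneous. Suppose that $\delta(Z,H_Z)<\theta$. Lemma \ref{flags}(b) and Proposition \ref{optimal}, applied to $T\times\Gm$, give a $\xi$-equivariant special test configuration of $Z$. Its central fiber $(Z',H_{Z'})$ carries a second action $\xi'$, with $\Phi(\xi')<0$. The weights of $T\times\xi$ on $Z'$ are the same as on $Z$, so $\Phi(\xi)=0$ on $Z'$.

Realize $\xi$ and $\xi'$ as commuting one parameter subgroups of the centralizer of $T$ in $GL(R_m)$, acting on the product of the Hilbert scheme and $\bfP(R_m)$. For $k\gg0$, the limit of $(X,H)$ under $k\xi+\xi'$ is the iterated limit $(Z',H_{Z'})$. This gives a special test configuration of $X$ with
$$\Phi(k\xi+\xi')\le k\Phi(\xi)+\Phi(\xi')<0,$$
which contradicts $\delta(X,H)\ge\theta$.
\end{proof}

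\section{Extension of semistable families}

In this section we construct a good moduli space for $\cM_{v,c}$. Let $\fo$ be a discrete valuation ring essentially of finite type over $\bfC$, with uniformizer $\pi$ and residue field $k$. Let $Q$ be one of the following graded rings:
\begin{align*}
(\mathrm S)&\quad Q=\fo[x,y]/(xy-\pi),\text{ where $x$ and $y$ have opposite degrees }\pm1;\\
(\Theta)&\quad Q=\fo[x],\text{ and we put }y=\pi.
\end{align*}
Let $U=\Spec Q\setminus\{x=y=0\}$. By \cite[Theorem A]{AHH} (see also \cite[Theorem 2.9, Remark 2.10]{ABHX}), a complex stack of finite type with affine diagonal has a separated good moduli space if, in both cases, every $\Gm$-equivariant family over $U$ extends equivariantly over $\Spec Q$.

\begin{proposition}\label{gms}
For $0\le c<1$, the stack $\cM_{v,c}$ has a separated good moduli space $M_{v,c}$.
\end{proposition}

\begin{proof}
Let $\cX^\circ\to U$ be an equivariant family in $\cM_{v,c}$.

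\emph{Step 1: the weights.} Over $x\neq0$ the family is $X\times\Gm$, for a family $(X,H)$ over $\fo$ with closed fiber $X_k$. The order of vanishing along the prime divisor $E=(x=0)$ restricts to a divisorial or trivial valuation $\nu$ of $X$. In case $(\Theta)$, $\nu$ comes from a special test configuration of the generic fiber. In case (S), it is the order along the closed fiber of the second model, the one given by $y\ne0$. Put $a=A_{X,X_k}(\nu)$. As in \eqref{rees}, the module of sections of $-mK_{\cX^\circ/U}$ is
$$\cR_m=\bigoplus_{p\in\bfZ}\{\sigma\in H^0(X,-mK_{X/\fo})\mid\nu(\sigma)-ma\ge p\}\,x^{-p}.$$
Each weight space $\cR_{m,\alpha}$ is a finite reflexive graded $Q$-module, and hence has a homogeneous basis $\{\sigma_{\alpha,j}x^{-p_{\alpha,j}}\}$. In the same way the line defining the auxiliary divisor has a generator $sx^{-p_s}$.

Define $D_m$ on $X$ by \eqref{basis} and $e_m$ by \eqref{em}. The number $e_m$ does not depend on the bases, and $\nu(D_m)=a+e_m$. The divisor $D_m$ restricts to an $m$-basis divisor on $X_k$. Put $\theta_m=\min\{1,\delta_m(X_{\bar k},H_{\bar k})\}$, so that $\theta_m\to1$. By inversion of adjunction,
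\begin{equation}\label{lcX}
(X,X_k+\theta_mD_m)\text{ is lc.}
\end{equation}

We claim that $e_m\to0$. In case $(\Theta)$, $-\lim e_m$ is the Futaki invariant of a $\Gm$-action on the semistable generic fiber of $E$, so it is zero. In case (S), \eqref{lcX} gives $\theta_m(a+e_m)\le a$, so $\limsup e_m\le0$. Exchanging $x$ and $y$ changes the sign of $e_m$, and the claim follows.

\emph{Step 2: finite generation.} For $0<t<\theta_m$, the pair $(X,t(D_m+X_k))$ is klt and log Fano over $\fo$. The log discrepancy of $\nu$ for this pair is $a-t(a+e_m)+(1-t)\nu(\pi)$, which is less than $1$ for $m$ large and $t$ close to $1$. By \cite[Corollaries 1.4.3 and 1.3.2]{BCHM}, the divisor of $\nu$, if $\nu$ is nontrivial, lies on a $\bfQ$-factorial model of Fano type over $\fo$, and multisection rings on that model are finitely generated. Hence $\cR=\bigoplus\cR_m$ is a finitely generated $Q$-algebra.

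Then $\cX=\Proj\cR$ is a normal flat equivariant extension of $\cX^\circ$. Its fiber $Z$ over the origin has codimension two, so $-K_\cX$ is $\bfQ$-Cartier and relatively ample.

\emph{Step 3: an inequality.} We compare $\cX$ with $X_Q=X\times_\fo\Spec Q$, as is done for Calabi-Yau pairs in \cite{ABB}. Let $\Gamma=\theta_mD_m+(1-\theta_m)\Gamma_0$, where $r_0\Gamma_0\in|-r_0K_X|$ is general. The fibers of $(X,\Gamma)$ are lc. So $(X_Q,\Gamma_Q+(xy=0))$ is lc, by inversion of adjunction in the form of \cite[Theorem 4.54]{Kol}.

Let a bar denote the closure in $\cX$ of the product of a divisor with $\Gm$. The pluri-anticanonical sections defining $\Gamma_Q$ on $X_Q$ define the divisor $\overline\Gamma+(\nu(\Gamma)-a)E$ on $\cX$. The two pairs with these boundaries are therefore crepant birational. Put $\Sigma=(xy=0)\subset\cX$. Since $\nu(\Gamma)\ge\theta_m(a+e_m)$, every divisorial valuation $w$ over $\cX$ satisfies
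\begin{equation}\label{key}
A_{\cX,\Sigma}(w)\ \ge\ \theta_m\,w(\overline D_m)-\epsilon_m\,w(x),\qquad \epsilon_m=a-\theta_m(a+e_m).
\end{equation}
This holds for every choice of homogeneous bases, and $\epsilon_m\to0$.

\emph{Step 4: the central fiber.} Letting $m\to\infty$ in \eqref{key}, we see that $(\cX,\Sigma)$ is lc. By \cite[Theorem 4.54]{Kol}, $Z$ is slc and in particular reduced. So $\Sigma$ is snc at the generic points of $Z$, and each component of $Z$ is an lc center.

Suppose that $W\subsetneq Z$ is an lc center, with lc place $w$. It is invariant under the connected group $T\times\Gm$. So some homogeneous eigensection $\sigma\in\cR_l$ vanishes on $W$, but not on some component of $Z$. Put $j=\lfloor m/2l\rfloor$. Restricting to that component, we see that the image of $\sigma^j\cR_{m-jl}$ in $\cR_m\otimes_Qk$ has dimension at least $\gamma m^n$ for large $m$, with $\gamma>0$ fixed. By the graded Nakayama lemma we can choose the homogeneous bases so that at least $\gamma m^n$ of their elements are divisible by $\sigma^j$. Then $\liminf w(\overline D_m)>0$, which contradicts \eqref{key}.

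Thus $Z$ is irreducible, and the only lc centers are $Z$ and the two components of $\Sigma$. So $(\cX,\Sigma)$ is dlt, and $Z$ is normal and klt by adjunction. It is geometrically connected since $\cR_0=Q$. If $c>0$, then \eqref{key} for an lc place with center $Z$ shows that $\overline H$ does not contain $Z$. The base is regular, so the base change condition on the canonical sheaf holds \cite{Kol}. We have therefore extended the family in $\cF$, or in $\cP$ if $c>0$.

The restriction of $\cX$ to $y=0$ is a special test configuration of $X_k$ with central fiber $Z$ and with $\Fut=-\lim e_m=0$. By Lemma \ref{preserve} with $\theta=1$, the central fiber is semistable.
\end{proof}

\section{Variation of the weight}

In this section we describe semistability for parameters near $(v,c)$. Let $(X_0,H_0)$ be a closed point of $\cM_{v,c}$, with reductive stabilizer $G$. By the slice theorem \cite[Theorem 4.12]{AHR}, there are an affine $G$-scheme $B$ of finite type with a fixed point $0$ and an \'etale map $B\git G\to M_{v,c}$ such that
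\begin{equation}\label{slice}
[B/G]\cong\cM_{v,c}\times_{M_{v,c}}B\git G,
\end{equation}
and $0$ corresponds to $(X_0,H_0)$. We call $B$ a \emph{slice}. We may shrink it by inverting an invariant function which does not vanish at $0$.

By \eqref{em}, the invariant $\Fut_{u,c'}$ of $(X_0,H_0)$ is a limit of real combinations of characters of $G$. So it is a real character, which we denote by $\chi_{u,c'}$.

\begin{proposition}\label{vgit}
After shrinking $B$, the following holds for all $(u,c')$ sufficiently close to $(v,c)$, where $c'=0$ if $c=0$. We have $\cM_{u,c'}\subset\cM_{v,c}$, and the $(u,c')$-semistable locus in $B$ is $B^{ss}(\chi_{u,c'})$.
\end{proposition}

\begin{proof}
We first arrange the following. If $\lambda$ fixes $t\in B$, then its weights on the fibers over $t$ and over $0$ agree, for each of the bundles $\cR_{m,\alpha}$ and for the line bundle spanned by $s$.

By reductivity, any one of these bundles becomes equivariantly isomorphic to the constant bundle with the same fiber at $0$ after shrinking $B$. By conjugation we may assume that $\lambda$ lies in a fixed maximal torus. Then only finitely many subsets of $B$ occur as connected components of fixed loci $B^\lambda$, and the weights of $\lambda$ are constant on each component. If the weights on such a subset differ from those at $0$ for some $\lambda$ and some bundle, one shrinking removes that subset. So finitely many shrinkings suffice.

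Consequently, whenever $\lim_{z\to0}\lambda(z)t$ exists, the resulting special test configuration of $X_t$ has $\Fut_{u,c'}=\langle\chi_{u,c'},\lambda\rangle$. Thus the $(u,c')$-semistable points lie in $B^{ss}(\chi_{u,c'})$.

Let $\eta$ be as in Corollary \ref{gap}, and choose $b\in(0,1)$ with $b^2>1-\eta$. For $(u,c')$ close to $(v,c)$, a comparison of the coefficients in \eqref{basis} gives
$$b\,\delta_{v,c}\le\delta_{u,c'}\le b^{-1}\delta_{v,c}$$
for all objects. This proves $\cM_{u,c'}\subset\cM_{v,c}$.

Suppose that $t\in B$ is not $(u,c')$-semistable. Then $b\le\delta_{u,c'}(X_t,H_t)<1$. Proposition \ref{optimal} and Lemma \ref{preserve} give a special test configuration with $\Fut_{u,c'}<0$ whose central fiber has $\delta_{u,c'}\ge b$. This fiber has $\delta_{v,c}\ge b^2$, so it lies in $\cM_{v,c}$. The resulting map $[\mathbf A^1/\Gm]\to\cM_{v,c}$ is constant on $M_{v,c}$. By \eqref{slice} it lifts to $[B/G]$, sending $1$ to $t$. Such a map is given by a one parameter subgroup $\lambda$ for which $\lim\lambda(z)t$ exists. Then $\langle\chi_{u,c'},\lambda\rangle<0$, so $t\notin B^{ss}(\chi_{u,c'})$.
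\end{proof}

\section{Weighted solitons on the Kuranishi family}

In this section we identify the closed points of $\cM_v$ and prove Theorem \ref{local}.

Let $\TT\supset T$ be a torus in $\Aut(X)$. A $\TT$-invariant quasi-monomial valuation $\nu$ can be twisted by a real cocharacter $\xi$ of $\TT$, see \cite{Li1}, \cite[\S3]{XZ}. The twist $\nu_\xi$ is again quasi-monomial, possibly trivial, and
\begin{equation}\label{twist}
\nu_\xi(\sigma)-mA(\nu_\xi)=\nu(\sigma)-mA(\nu)+\langle\alpha,\xi\rangle
\end{equation}
for $\sigma\in R_m$ of $\TT$-weight $\alpha$. Suppose that $\Fut_v$ vanishes on $\TT$. Then $A-S_v$ is unchanged by twists. Moreover $0$ is the weighted barycenter of the moment polytope of $\TT$, and so it is an interior point.

\begin{lemma}\label{convex}
Suppose that $0$ is an interior point of the moment polytope of $\TT$. Let $\phi(m,\alpha)$ be a superadditive real function on the semigroup of $\TT$-weights, with $\phi_0:=\sup_m\phi(m,0)/m<\infty$. Then there is $\xi$ such that $\phi(m,\alpha)+\langle\alpha,\xi\rangle\le m\phi_0$ for all $(m,\alpha)$.
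\end{lemma}

\begin{proof}
Consider the convex hull of the points $(\alpha/m,z)$ with $z\le\phi(m,\alpha)/m$. A convex combination with first coordinate $0$ is a limit of rational ones with the same property. By superadditivity its last coordinate is at most $\phi_0$. So the hull has a supporting hyperplane through $(0,\phi_0)$. This hyperplane is not vertical, because $0$ is an interior point.
\end{proof}

\begin{lemma}\label{uniform}
There is $c_1\in(0,1)$, depending only on $h$ and $v$, with the following property. Let $X$ be a closed point of $\cM_v$ and $\TT$ a maximal torus of $\Aut^T(X)$. Then $(X,H)$ is $(v,c_1)$-semistable for every nonzero $\TT$-invariant section $s$ of any degree.
\end{lemma}

\begin{proof}
By \eqref{compare}, $\nu(H)\le(n+1)C_vA(\nu)$. Hence $\delta_{v,c}(X,H)\ge(1+c(n+1)C_v)^{-1}$. Suppose that $\delta_{v,c}(X,H)<1$. Lemma \ref{flags}(b), Proposition \ref{optimal} and Lemma \ref{preserve} give a $\TT$-equivariant special test configuration, with central fiber $(Z,H_Z)$ and action $\xi$, such that $\Fut_{v,c}(\xi)<0$ and
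$$\delta_{v,0}(Z)\ge(1-c)\,\delta_{v,c}(Z,H_Z)\ge\frac{1-c}{1+c(n+1)C_v}.$$
If $c$ is small in terms of $h$ and $v$, then $Z$ is $v$-semistable by Corollary \ref{gap}. Since $X$ is a closed point, $Z\cong X$ as $T$-varieties. The torus $\TT$ acts effectively on $Z$, so it is a maximal torus of $\Aut^T(Z)$ and contains $\xi$. Thus $\xi$ has weight $0$ on the section defining $H_Z$. We get $\Fut_{v,c}(\xi)=(1-c)\Fut_v(\xi)=0$, a contradiction.
\end{proof}

The analytic input of this paper is the theorem of Han-Li \cite[Theorem 1.7]{HL}. In terms of valuations it reads as follows. Let $\TT$ be a maximal torus of $\Aut^T(X)$, and put $J=\tau-S_v$. Then $X$ has a $v$-soliton if and only if there is $\gamma>0$ such that
\begin{equation}\label{HanLi}
A(\nu)-S_v(\nu)\ge\gamma\inf_\xi J(\nu_\xi)
\end{equation}
for the valuations $\nu$ of all $\TT$-equivariant special test configurations.

The next proposition is a form of the known Yau-Tian-Donaldson correspondence for weighted solitons (\cite{HL}, \cite{BLXZ}, \cite{Li2}). We derive the form that we need.

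\begin{proposition}\label{ytd}
$X$ has a $v$-soliton if and only if it is a closed point of $\cM_v$.
\end{proposition}

\begin{proof}
Let $X$ be a closed point, and let $\nu$ be $\TT$-invariant. Apply Lemma \ref{convex} to the maximum $\phi(m,\alpha)$ of $\nu$ on the nonzero sections of degree $m$ and $\TT$-weight $\alpha$. By \eqref{twist}, the resulting $\xi$ satisfies $J(\nu_\xi)\le\phi_0-S_v(\nu)$. Lemma \ref{uniform} gives $A(\nu)\ge c_1\phi_0+(1-c_1)S_v(\nu)$. So \eqref{HanLi} holds with $\gamma=c_1$.

Conversely, assume \eqref{HanLi}. Then $X$ is $v$-semistable by Lemma \ref{flags}(b) and Proposition \ref{optimal}. Let $Z$ be the closed point in its closure. In a slice at $Z$, Kempf's theorem \cite[Corollary 4.5]{Kem} gives a one parameter subgroup which commutes with $\TT$ and degenerates $X$ to $Z$. This test configuration has $\Fut_v=0$, so its valuation satisfies $\inf_\xi J(\nu_\xi)=0$.

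Now $J(\nu_\xi)$ is the maximum minus the weighted mean of the linear function $(\xi,1)$ on the moment polytope of $Z$ for $\TT\times\Gm$. It is piecewise linear in $\xi$, so it vanishes for some $\xi$. That linear function is then constant on the polytope. This means that the filtration of $\nu$ has one jump on each $\TT$-weight space, depending linearly on $(m,\alpha)$. Hence $\gr_\nu R\cong R$ and $X\cong Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
By Proposition \ref{ytd}, $X_0$ is a closed point of $\cM_v$. Take a slice $B$ as in Proposition \ref{vgit}, with $c=0$. The map $B\to\cF$ is smooth and the orbit of $0$ is a point, so the family over $B$ is miniversal at $0$. By \eqref{slice}, $\Aut^T(X_t)=G_t$.

For $u$ close to $v$, Proposition \ref{vgit} gives
$$[B^{ss}(\chi_u)/G]\cong\cM_u\times_{M_v}B\git G .$$
A complex point of $\cM_u$ is closed if and only if it is closed in its fiber over $M_v$. The same holds for $[B^{ss}(\chi_u)/G]$ over $B\git G$, and the corresponding fibers are isomorphic. So $X_t$ is a closed point of $\cM_u$ if and only if $t$ is $\chi_u$-polystable. Proposition \ref{ytd} for the weight $u$ gives the equivalence of (1) and (2). The statement for $u=v$ follows from $\chi_v=0$.
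\end{proof}

\begin{proof}[Proof of Corollary \ref{all}]
Assume (1). The fiber of $B\to B\git G$ through $0$ contains only one closed orbit, namely $\{0\}$. So $0$ is isolated in its fiber. By semicontinuity of the fiber dimension, every $t$ near $0$ is isolated in its fiber. It is therefore fixed by the identity component of $G$, which gives (3). Clearly (3) implies (2). If (2) holds at $t$, then $G\cdot t$ is finite, hence closed, and (1) holds at $t$.
\end{proof}

\section{Properness of the moduli space}

In this section we fill in a family over a punctured curve. We first do so for $c$ close to $1$, and then decrease $c$ to $0$.

\begin{lemma}\label{start}
Let $X$ be a Fano $T$-variety such that $\Fut_v$ vanishes on $T$. Then there are $r$, $0\ne s\in R_{r,0}$ and $c_0\in(0,1)$ such that $(X,H)$ is $(v,c_0)$-semistable.
\end{lemma}

\begin{proof}
Since $0\in P$, we can choose a multiple $r\ge2$ of $r_0$ such that $R_{r,0}$ is nonzero and generates $\bigoplus_jR_{jr,0}$. Take a general $s\in R_{r,0}$. By Bertini's theorem $(X,rH)$ is lc outside the base locus of $R_{r,0}$.

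Let $\nu$ be an invariant valuation, and apply Lemma \ref{convex} to $\phi(m,\alpha)=-\nu(R_{m,\alpha})$. After a twist, which does not change $A-S_{v,c}$, we may assume that $\nu(R_{r,0})/r\le\nu(R_m)/m=0$. Then the center of $\nu$ is not contained in the base locus, so $\nu(H)\le A(\nu)/2$. Therefore
$$S_{v,c}(\nu)\le\Big(\frac c2+\frac{1-c}{\delta_{v,0}(X)}\Big)A(\nu).$$
Here $\delta_{v,0}(X)>0$, because $S_v\le C_vS_1$ and the usual $\delta$-invariant is positive \cite{BJ}. The right hand side is at most $A(\nu)$ for $c$ close to $1$.
\end{proof}

\begin{proposition}\label{proper}
Let $(C,p)$ be a smooth pointed curve. After a finite base change, every family in $\cM_v$ over $C\setminus\{p\}$ extends to a family in $\cM_v$ over $C$. In particular $M_v$ is proper.
\end{proposition}

\begin{proof}
We freely shrink $C$ around $p$ and pass to finite covers. By Li-Xu \cite[Theorem 1]{LX1}, the family extends to a $\bfQ$-Gorenstein family of klt Fano varieties over $C$. This can be done $T$-equivariantly. Indeed, one starts from the flat limit in the $T$-fixed Hilbert scheme and uses equivariant resolutions. The other steps of their construction are base changes, normalizations and steps of the minimal model program, and these are equivariant for a connected group.

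The restriction of $\Fut_v$ to $T$ depends only on $h$, so it vanishes on the fiber over $p$. Apply Lemma \ref{start} to this fiber, and extend $s$ to an invariant section over $C$. By openness we may assume that the fibers over $C\setminus\{p\}$ are $(v,c_0)$-semistable. They are also $(v,0)$-semistable. Since $S_{v,c}$ is affine in $c$, they are $(v,c)$-semistable for all $c\in[0,c_0]$.

Let $I$ be the set of $c\in[0,c_0]$ for which this family of pairs over $C\setminus\{p\}$ has a $(v,c)$-semistable extension after a finite base change. Then $c_0\in I$. Put $c=\inf I$. For $c'\ge c$ we have $S_{v,c}\le\frac{1-c}{1-c'}S_{v,c'}$. So a $(v,c')$-semistable pair has $\delta_{v,c}\ge\frac{1-c'}{1-c}$. Taking $c'\in I$ close to $c$ and using Corollary \ref{gap}, we see that $c\in I$.

Suppose that $c>0$, and take an extension $C\to\cM_{v,c}$. Let $B$ be a slice at the closed point in the closure of the image of $p$, shrunk as in Proposition \ref{vgit}. The map $B\to\cM_{v,c}$ is smooth and its image contains the image of $p$. So we may lift the extension to a map $C\to B$. Choose $c'\in(0,c)$ close to $c$, and put $\chi=\chi_{v,c'}$. By Proposition \ref{vgit}, $C\setminus\{p\}$ maps to $B^{ss}(\chi)$.

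For a point of $B$, the cocharacters of a fixed maximal torus which have a limit at that point form one of finitely many rational polyhedral cones. So $B^{ss}(\chi)$ depends only on the signs of finitely many rational linear forms in $\chi$, and it equals $B^{ss}(\chi')$ for an integral character $\chi'$. It therefore has a good quotient which is projective over $B\git G$, see \cite{Kin}. The map from $C\setminus\{p\}$ to $B\git G$ extends over $p$, and hence so does the map to this quotient. By semistable reduction in GIT \cite[Theorem A.8]{AHH}, the map to $[B^{ss}(\chi)/G]$ extends over $p$ after a finite base change. Proposition \ref{vgit} now shows that $c'\in I$, a contradiction.

Hence $0\in I$. Every punctured curve in $M_v$ lifts to $\cM_v$ after shrinking and a finite cover, and $M_v$ is separated. So $M_v$ is proper.
\end{proof}

\section{Projectivity of the moduli space}

In this section we construct a weighted CM line bundle and show that it is ample. Choose $r_0$ so that, on every member of $\cM_v$, the ring $\bigoplus_jR_{jr_0}$ is generated by $R_{r_0}$ with quadratic relations. Put
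$$L_m=-\sum_\alpha a_{m,\alpha}\det\cR_{m,\alpha}\ \in\ \operatorname{Pic}(\cM_v)\otimes\bfR .$$
Let $f:\cX\to C$ be a family in $\cM_v$ over a smooth projective curve. The Harder-Narasimhan filtrations of the bundles $\cR_m$ induce a linearly bounded multiplicative invariant filtration on each fiber, c.f. \cite{CP}, \cite{XZ}. By Lemma \ref{okounkov}, $d_m=\deg L_m|_C$ converges to a number $d$.

\begin{lemma}\label{CM}
There is an $\bfR$-line bundle $L$ on $M_v$ with $\deg L|_C=d$ for every such family.
\end{lemma}

\begin{proof}
The Koszul complexes with terms $\bigwedge^i\cR_{r_0}\otimes\cR_{m-ir_0}$ are exact for large $m$. Taking weight spaces and determinants, we see that the $\det\cR_{m,\alpha}$ generate a finitely generated subgroup $\Pi\subset\operatorname{Pic}(\cM_v)$.

Consider two kinds of linear forms on $\Pi\otimes\bfR$: degrees on curves, and weights of one parameter subgroups of stabilizers. Their values on $L_m$ converge, to $d$ in the first case and to $\pm\Fut_v=0$ in the second. As $\Pi\otimes\bfR$ is finite dimensional, one of its elements $L$ realizes all these limits. The forms of the second kind are integral. So $L$ is a real combination of line bundles on which the identity components of all stabilizers act trivially. The stabilizers have a bounded number of components. Hence powers of these bundles have trivial stabilizer actions, and they descend to $M_v$ by \cite[Theorem 10.3]{Alp}.
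\end{proof}

Write $K=K_{\cX/C}$, let $F$ be the class of a fiber, and let $g$ be the genus of $C$. We use the semipositivity theorem \cite[Proposition 6.3]{CP}: if $\Gamma\ge0$, the pair $(X_t,\Gamma_t)$ is klt for some $t$, $N$ is Cartier and $N-K-\Gamma$ is ample, then $f_*\cO(N)$ is nef. Below, $\Gamma$ is a positive real combination of effective Cartier divisors. This is allowed, because its coefficients can be lowered slightly to rational numbers. One consequence is the following:
\begin{equation}\label{semipos}
\text{if }0\le\Gamma\equiv-K-aF\text{ and }(X_t,\Gamma_t)\text{ is lc for some }t,\text{ then }a\le0.
\end{equation}
Indeed, if $a>1$, the theorem applied to $(1-\epsilon)\Gamma$ and $N=-F$ gives a contradiction. Any $a>0$ becomes larger than $1$ on a finite cover of $C$.

A bundle on $C$ with minimal slope $\mu_{\min}\ge2g$ is globally generated. So a vector of $R_m(X_t)$ lying in the Harder-Narasimhan piece with slopes $\ge\mu$ extends to a section of $-mK+\lceil2g-\mu\rceil F$.

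\begin{lemma}\label{slopes}
\begin{enumerate}
\item[(a)] We have $d\ge0$.
\item[(b)] Suppose that a torus $\TT\supset T$ acts fiberwise on $\cX$, that some fiber $X_t$ is a closed point of $\cM_v$, and that $\TT$ is a maximal torus of $\Aut^T(X_t)$. Then, after twisting $\cX$ by a $\TT$-torsor on $C$,
$$\mu_{\max}(\cR_m)\le mb\,(d+1)\ \text{ for all }m,\qquad\mu_{\min}(\cR_{r_0})\ge-b\,(d+1).$$
Here $b$ depends only on $v$, $r_0$ and the Hilbert function for $\TT$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $(X_t,H)$ is $(v,c)$-semistable, and that $s\in R_r(X_t)$ lies in the piece with slopes $\ge\mu$. Take an $m$-basis divisor on $X_t$ compatible with the Harder-Narasimhan filtrations. Extend the basis vectors and $s^m$ as above. We obtain an effective divisor
$$D_m\equiv-K-\big(c\mu/r-(1-c)d_m+o(1)\big)F .$$
Put $\theta_m=\min\{1,\delta_m(X_t,H)\}$, which tends to $1$. Let $r_0\Gamma_0$ be a general member of a fixed very ample system $|-r_0K+lF|$. Apply \eqref{semipos} to $\theta_mD_m+(1-\theta_m)\Gamma_0$ and let $m\to\infty$. This gives
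\begin{equation}\label{slopeineq}
c\mu/r\le(1-c)d .
\end{equation}
The case $c=0$ is (a).

For (b), let $\alpha$ denote $\TT$-weights. The constants $b_i$ below depend only on the same data as $b$. By Lemma \ref{uniform} and \eqref{slopeineq}, $\mu_{\max}(\cR_{r,0})\le rd/c_1$ for all multiples $r$ of $r_0$. The function $\mu_{\max}(\cR_{m,\alpha})$ is superadditive, because tensor products of semistable bundles are semistable. Apply Lemma \ref{convex} to it, and round $\xi$ to an integral cocharacter $\xi'$. Twist $\cX$ by the torsor induced through $\xi'$ from a line bundle of degree one. This shifts the slopes of $\cR_{m,\alpha}$ by $\langle\alpha,\xi'\rangle$. It changes neither the map to $M_v$ nor $d$. We obtain $\mu_{\max}(\cR_m)\le mb_1(d+1)$.

By \eqref{compare} and Lemma \ref{flags}(b), there is $b_2\ge1$ such that $\tau\le b_2A$ for all divisorial valuations of $X_t$. Fix a rational $\theta>0$ with $(r_0+1)b_2\theta<1$. As $\mu$ runs over the slopes of $\cR_m$, the numbers $b_1(d+1)-\mu/m$ are nonnegative and have weighted mean $b_1(d+1)+d_m$. By Markov's inequality we can choose $b_3$ so that, for $m$ large and divisible, the piece $V\subset R_m(X_t)$ with slopes $\ge-mb_3(d+1)$ has codimension less than $\dim R_{\theta m}$.

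Given a divisorial valuation $w$ of $X_t$, choose $\sigma\in R_{(1-\theta)m}$ with $w(\sigma)=0$. Then $V\cap\sigma R_{\theta m}\neq0$, so $w(V)\le\theta mb_2A(w)$. Hence, for $m\Gamma_t$ a general member of $V$, the pair $(X_t,(r_0+1)\Gamma_t)$ is klt. The divisor $\Gamma_t$ extends to an effective $\Gamma\equiv-K+aF$ with $0<a\le b_3(d+1)+1$.

Let $l$ be the smallest integer larger than $(r_0+1)a$, and put $N=-r_0K+lF$. The divisor
$$N-K-(r_0+1-\epsilon)\Gamma\equiv-\epsilon K+\big(l-(r_0+1-\epsilon)a\big)F$$
is ample for small $\epsilon>0$. So $f_*\cO(N)$ is nef, that is, $\mu_{\min}(\cR_{r_0})\ge-l$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{global}]
By Corollary \ref{gap} and Propositions \ref{gms}, \ref{ytd} and \ref{proper}, it remains to show that $L$ is ample. We use the Nakai-Moishezon criterion for $\bfR$-line bundles on proper algebraic spaces \cite{FM}. Thus we must prove $L^e\cdot W>0$ for each integral closed subspace $W\subset M_v$ of dimension $e>0$. By Proposition \ref{proper}, every complete curve in $M_v$ has a finite cover which lifts to $\cM_v$. So $L$ is nef by Lemma \ref{slopes}(a).

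In a slice, the union of the closed orbits is constructible and surjects onto the quotient. Hence there are a smooth projective variety $Y$, a generically finite surjection $Y\to W$, and a lift $Y^\circ\to\cM_v$ over a dense open set, all of whose fibers are closed points. After a further finite cover, we can spread out a split maximal torus of the generic stabilizer. So we may assume that a torus $\TT$ acts fiberwise, and that it is maximal in $\Aut^T$ of each fiber. Let $f_1,\dots,f_e$ be a transcendence basis of $\bfC(W)$, and put $f_0=1$. After blowing up $Y$, these functions define a generically finite morphism $\psi:Y\to\bfP^e$.

The next step is a variant of Koll\'ar's ampleness lemma. Let $E$ be the $\TT$-module $R_{r_0}$, let $G'=GL(E)^{\TT}$, and put $q=\dim R_{2r_0}$. A fiber over $Y^\circ$, together with an equivariant identification of its $R_{r_0}$ with $E$, gives a point in the Grassmannian of $q$-dimensional quotients of $\operatorname{Sym}^2E$. This point determines the fiber as a $\TT$-variety. Let $\Xi$ be the closure of the set of these points. It is irreducible, and the $f_i$ descend to $G'$-invariant rational functions on it.

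Let $\bfC[\Xi]$ be the Pl\"ucker coordinate ring. For some $l>0$ the $G'$-module
$$V=\{\sigma\in\bfC[\Xi]_l\mid f_i\sigma\in\bfC[\Xi]_l\text{ for all }i\}$$
is nonzero. It is a subquotient of $E^{\otimes2ql}$, and hence a direct summand. Shrink $Y^\circ$ so that the $f_i$ are regular on it and the corresponding points of $\Xi$ avoid the base locus of $V$.

Let $C\to Y$ be a smooth projective curve meeting $Y^\circ$. Apply Proposition \ref{proper} to the torus $\TT$, using Lemma \ref{flags}(b). After a finite cover, the family extends to a $\TT$-equivariant family in $\cM_v$ over all of $C$. Twist it as in Lemma \ref{slopes}(b). The module $V$ then gives a direct summand $\mathcal V$ of $\cR_{r_0}^{\otimes2ql}$. The maps $\sigma\mapsto f_i\sigma$ give a nonzero homomorphism from $\mathcal V$ to the sum of $e+1$ copies of $(\det\cR_{2r_0})^{\otimes l}$. It factors through the line subbundle $(\det\cR_{2r_0})^{\otimes l}\otimes\psi^*\cO(-1)$. Therefore
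$$\deg\psi^*\cO(1)|_C\le l\deg\cR_{2r_0}-2ql\,\mu_{\min}(\cR_{r_0})\le b'(d+1),$$
where $b'>0$ does not depend on $C$. Applying this to covers of $C$ of large degree, we obtain $(b'L-\psi^*\cO(1))\cdot C\ge0$.

This applies in particular to general complete intersections of very ample divisors on $Y$. Passing to limits, we see that $b'L-\psi^*\cO(1)$ has nonnegative intersection with any $e-1$ nef classes. Both $L$ and $\psi^*\cO(1)$ are nef. Replacing one factor at a time, we get
$$(b'L)^e\cdot Y\ \ge\ (\psi^*\cO(1))^e\ >\ 0 .$$
Hence $L^e\cdot W>0$, and $M_v$ is projective.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AZ} H. Abban and Z. Zhuang, K-stability of Fano varieties via admissible flags, Forum Math. Pi 10 (2022).
\bibitem{Alp} J. Alper, Good moduli spaces for Artin stacks, Ann. Inst. Fourier 63 (2013).
\bibitem{ABHX} J. Alper, H. Blum, D. Halpern-Leistner and C. Xu, Reductivity of the automorphism group of K-polystable Fano varieties, Invent. Math. 222 (2020).
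\bibitem{AHR} J. Alper, J. Hall and D. Rydh, A Luna \'etale slice theorem for algebraic stacks, Ann. of Math. 191 (2020).
\bibitem{AHH} J. Alper, D. Halpern-Leistner and J. Heinloth, Existence of moduli spaces for algebraic stacks, Invent. Math. 234 (2023).
\bibitem{ABB} K. Ascher, D. Bejleri, H. Blum, K. DeVleming, G. Inchiostro, Y. Liu and X. Wang, Moduli of boundary polarized Calabi-Yau pairs, arXiv:2307.06522.
\bibitem{ADL} K. Ascher, K. DeVleming and Y. Liu, Wall crossing for K-moduli spaces of plane curves, arXiv:1909.04576.
\bibitem{BW} R. Berman and D. Witt Nystr\"om, Complex optimal transport and the pluripotential theory of K\"ahler-Ricci solitons, arXiv:1401.8264.
\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. 23 (2010).
\bibitem{BHLX} H. Blum, D. Halpern-Leistner, Y. Liu and C. Xu, On properness of K-moduli spaces and optimal degenerations of Fano varieties, arXiv:2011.01895.
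\bibitem{BJ} H. Blum and M. Jonsson, Thresholds, valuations, and K-stability, Adv. Math. 365 (2020).
\bibitem{BLX} H. Blum, Y. Liu and C. Xu, Openness of K-semistability for Fano varieties, Duke Math. J. 171 (2022).
\bibitem{BLXZ} H. Blum, Y. Liu, C. Xu and Z. Zhuang, The existence of the K\"ahler-Ricci soliton degeneration, Forum Math. Pi 11 (2023).
\bibitem{BLXZ2} H. Blum, Y. Liu, C. Xu and Z. Zhuang, Relative stability theory and properness of K-moduli spaces, arXiv:2510.06197.
\bibitem{BLZ} H. Blum, Y. Liu and C. Zhou, Optimal destabilization of K-unstable Fano varieties via stability thresholds, Geom. Topol. 26 (2022).
\bibitem{BX} H. Blum and C. Xu, Uniqueness of K-polystable degenerations of Fano varieties, Ann. of Math. 190 (2019).
\bibitem{Bou} S. Boucksom, Corps d'Okounkov, Ast\'erisque 361 (2014).
\bibitem{BC} S. Boucksom and H. Chen, Okounkov bodies of filtered linear series, Compos. Math. 147 (2011).
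\bibitem{BHJ} S. Boucksom, T. Hisamoto and M. Jonsson, Uniform K-stability, Duistermaat-Heckman measures and singularities of pairs, Ann. Inst. Fourier 67 (2017).
\bibitem{Bro} T. Br\"onnle, Deformation constructions of extremal metrics, thesis, Imperial College London, 2011.
\bibitem{CSYZ} H.-D. Cao, X. Sun, S.-T. Yau and Y. Zhang, On deformations of Fano manifolds, Math. Ann. 383 (2022).
\bibitem{CP} G. Codogni and Zs. Patakfalvi, Positivity of the CM line bundle for families of K-stable klt Fano varieties, Invent. Math. 223 (2021). Numbering as in arXiv:1806.07180.
\bibitem{Del} T. Delcroix, Weight sensitivity in K-stability of Fano varieties, arXiv:2411.07864.
\bibitem{FM} O. Fujino and K. Miyamoto, Nakai-Moishezon ampleness criterion for real line bundles, Math. Ann. 385 (2023).
\bibitem{Fuj} K. Fujita, A valuative criterion for uniform K-stability of $\bfQ$-Fano varieties, J. Reine Angew. Math. 751 (2019).
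\bibitem{Fut} A. Futaki, Deformations of Fano manifolds with weighted solitons, arXiv:2305.03544.
\bibitem{Hal} M. Hallam, doctoral thesis, University of Oxford, 2022; as quoted in \cite{Fut}.
\bibitem{HL} J. Han and C. Li, On the Yau-Tian-Donaldson conjecture for generalized K\"ahler-Ricci soliton equations, Comm. Pure Appl. Math. 76 (2023). Numbering as in arXiv:2006.00903.
\bibitem{Ino} E. Inoue, The moduli space of Fano manifolds with K\"ahler-Ricci solitons, Adv. Math. 357 (2019).
\bibitem{Jia} C. Jiang, Boundedness of $\bfQ$-Fano varieties with degrees and alpha-invariants bounded from below, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020).
\bibitem{Kem} G. Kempf, Instability in invariant theory, Ann. of Math. 108 (1978).
\bibitem{Kin} A. King, Moduli of representations of finite dimensional algebras, Quart. J. Math. 45 (1994).
\bibitem{Kol} J. Koll\'ar, Families of varieties of general type, Cambridge Univ. Press, 2023.
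\bibitem{Li1} C. Li, $G$-uniform stability and K\"ahler-Einstein metrics on Fano varieties, Invent. Math. 227 (2022).
\bibitem{Li2} C. Li, Notes on weighted K\"ahler-Ricci solitons and application to Ricci-flat K\"ahler cone metrics, arXiv:2107.02088.
\bibitem{LWX1} C. Li, X. Wang and C. Xu, On the proper moduli spaces of smoothable K\"ahler-Einstein Fano varieties, Duke Math. J. 168 (2019).
\bibitem{LWX2} C. Li, X. Wang and C. Xu, Algebraicity of the metric tangent cones and equivariant K-stability, J. Amer. Math. Soc. 34 (2021).
\bibitem{LX1} C. Li and C. Xu, Special test configuration and K-stability of Fano varieties, Ann. of Math. 180 (2014).
\bibitem{LX2} C. Li and C. Xu, Stability of valuations: higher rational rank, Peking Math. J. 1 (2018).
\bibitem{LXZ} Y. Liu, C. Xu and Z. Zhuang, Finite generation for valuations computing stability thresholds and applications to K-stability, Ann. of Math. 196 (2022).
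\bibitem{MW} M. Miao and L. Wang, K\"ahler-Ricci solitons on Fano threefolds with non-trivial moduli, arXiv:2309.14212.
\bibitem{Oda} Y. Odaka, Compact moduli of Calabi-Yau cones and Sasaki-Einstein spaces, preprint, 2024.
\bibitem{ST} L. M. Sektnan and C. Tipler, Analytic K-semistability and local wall-crossing, arXiv:2212.08383.
\bibitem{Sze} G. Sz\'ekelyhidi, The K\"ahler-Ricci flow and K-polystability, Amer. J. Math. 132 (2010).
\bibitem{Xu} C. Xu, K-stability of Fano varieties, Cambridge Univ. Press, 2025.
\bibitem{XZ} C. Xu and Z. Zhuang, On positivity of the CM line bundle on K-moduli spaces, Ann. of Math. 192 (2020).

\end{thebibliography}

\end{document}
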